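\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,enumerate}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{claim}{}[theorem]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\newenvironment{subproof}{\begin{proof}[Subproof]}{\end{proof}}
\newcommand{\bF}{\mathbb F}
\newcommand{\E}{\mathbb E}
\newcommand{\cP}{\mathcal P}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\eps}{\epsilon}
\newcommand{\nm}[1]{\lVert #1\rVert}
\DeclareMathOperator{\PG}{PG}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\codim}{codim}

\begin{document}
\title[Geometric Erd\H{o}s-Hajnal]{The Erd\H{o}s-Hajnal conjecture holds in projective geometries}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the multicoloured geometric Erd\H{o}s-Hajnal conjecture of Chun, Douthitt, Ge, Huynh, Kroeker and Nelson. For every prime power $q$ and every colouring $c_0$ of $\PG(k-1,q)$, each colouring of $\PG(n-1,q)$ without a copy of $c_0$ misses a colour on a subspace whose dimension is a fixed power of $n$. In particular, all off-diagonal vector space Ramsey numbers grow polynomially.

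The main step is a higher-order regularity theorem with polynomial bounds that is valid in every characteristic. It builds on the method of Kelley and Meka and on a recent theorem of Mili\'cevi\'c about Freiman multihomomorphisms.
\end{abstract}
\maketitle
\sloppy

\section{Introduction}

Erd\H{o}s and Hajnal [\ref{eh}] conjectured that excluding a fixed induced subgraph forces a clique or stable set of polynomial size, and proposed a version for edge-colourings of complete graphs. Chun, Douthitt, Ge, Huynh, Kroeker and Nelson [\ref{src}] recently carried the problem over to finite geometries.

We regard $\PG(n-1,q)$ as the set of one-dimensional subspaces of $\bF_q^n$, and `dimension' always means linear dimension. A colouring $c$ of the points of $\PG(n-1,q)$ \emph{contains} a colouring $c_0$ of $\PG(k-1,q)$ if $c_0=c\circ\psi$ for some injective linear map $\psi:\bF_q^k\to\bF_q^n$. Otherwise $c$ is \emph{$c_0$-free}.

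\begin{conjecture}[Multicoloured geometric Erd\H{o}s-Hajnal conjecture]\label{conj}
Let $c_0$ be a colouring of $\PG(k-1,q)$ with colours from $\{1,\dots,s\}$. There are $\delta,C>0$ such that every $c_0$-free colouring of $\PG(n-1,q)$ with these colours omits one of them on a subspace of dimension at least $Cn^\delta$.
\end{conjecture}

In [\ref{src}] this is proved for the non-rainbow colourings of $\PG(1,2)$, and for the rainbow colouring when $s=3$. For $s=2$ it is also proved there for the balanced colouring of $\PG(1,3)$ and for the claw in $\PG(2,2)$.

\subsection*{Results}
We prove the conjecture in full.

\begin{theorem}\label{main}
For every prime power $q$ and every $k\ge1$ there is a constant $C$ with the following property. If $c_0$ is a colouring of $\PG(k-1,q)$, and $r\ge2$ and $n\ge r^C$, then every $c_0$-free colouring of $\PG(n-1,q)$ omits some colour of $c_0$ on an $r$-dimensional subspace.
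\end{theorem}

With two colours, this is the `induced' conjecture of [\ref{src}].

\begin{corollary}
Let $H\subseteq\PG(k-1,q)$, and let $r\ge2$ and $n\ge r^C$. If $X\subseteq\PG(n-1,q)$ has no induced restriction isomorphic to $H$, then $X$ or its complement contains an $r$-dimensional subspace.
\end{corollary}

Let $R_q(k,r)$ be the least $n$ for which every red-blue colouring of $\PG(n-1,q)$ has a red $k$-dimensional or a blue $r$-dimensional subspace. It exists by a theorem of Graham, Leeb and Rothschild [\ref{glr}]. Taking $c_0$ to be constant gives the following.

\begin{corollary}
For all $q$ and $k$ there is a constant $C$ such that $R_q(k,r)\le r^C$ for all $r\ge2$.
\end{corollary}

Hunter and Pohoata [\ref{hp}] proved this for $q=k=2$. Frederickson and Yepremyan [\ref{fy}] gave an exponential bound for $R_3(2,r)$, and tower-type bounds for all $k$ when $q\le3$. For larger fields the earlier bounds come from the Hales-Jewett theorem; see [\ref{bk}]. Our exponents are large, and we make no attempt to optimize them.

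\subsection*{The proof}
Most of the paper is devoted to Theorem~\ref{stable}. It says, roughly, that a function $F$ on tuples of vectors admits no higher-order density increment once it is restricted to a suitable subspace of polynomial dimension. A single increment is found on a level set of polynomials, and passing to a subspace of that level set costs a power of the dimension, so this step cannot be iterated. Instead we form a new function $F^+$, which records the best mean of $F$ on a level set of degree-$d$ polynomials inside a small subspace, with a penalty for the number of polynomials. We then apply the theorem of one order lower to $F^+$. Section~\ref{countsec} uses Theorem~\ref{stable} to find an affine subspace that omits a colour, and Section~\ref{ehsec} uses it again to obtain a linear one.

The deepest input is Mili\'cevi\'c's Theorem~\ref{mil}. Sifting, and the principle that upper bounds on densities force correct counts, are due to Kelley and Meka [\ref{km}]. Grid norms were used in this way by Kelley, Lovett and Meka [\ref{klm}]. The plan of combining these methods with quasipolynomial inverse theory should be credited to the recent work [\ref{oa}] on progressions in the integers, although we use no result from it. Regular families of polynomials go back to Green and Tao [\ref{gt}], and Lampert and Ziegler [\ref{lz}] obtained polynomial bounds by treating one degree at a time.

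\section{Preliminaries}

Until the end of Section~\ref{stabsec}, vector spaces are finite-dimensional over $\bF=\bF_p$, where $p$ is prime, and $d\ge2$ is an integer. The letter $C$ denotes a constant depending only on $p$ and $d$, whose value may change between occurrences; in a hypothesis such as $w\ge K^C$ it is taken sufficiently large. Throughout, $K\ge2$ is an integer. A statement holds \emph{for all large $N'$} if it holds for all multiples $N'$ of some positive integer that is at most $K^C$ and depends only on the numerical parameters. Averages are uniform, $\chi(x)=e^{2\pi ix/p}$, and functions named $F$ take values in $[0,1]$.

We identify $V^t$ with the space of linear maps $\bF^t\to V$. For a function $F$ on $V^t$, a linear map $\phi:U\to V$ and $x\in V^t$, define functions on $U^t$ by
\[\phi^*F(g)=F(\phi g),\qquad F_{x,\phi}(g)=F(x+\phi g).\]
Other objects are pulled back in the same way. We often use that a random $g\in(\bF^w)^s$ is injective with probability at least $1-p^{s-w}$, and that if $g$ is injective and $\phi\in V^w$ is uniform, then so is $\phi g$. A \emph{box} is a set $x+W^t\subseteq V^t$, where $W$ is a subspace of $V$. Its \emph{codimension} is that of $W$.

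For $y\in E^d$, write $\Sigma y=y_1+\dots+y_d$. A \emph{cylinder function} on $E^d$ is a product of functions of modulus at most $1$, each of which omits one of the $y_i$. If $b$ is a cylinder function, then $|\E_yH(\Sigma y)b(y)|$ is at most the Gowers norm $\nm H_{U^d}$.

A \emph{form} on $E$ is a $d$-linear map $\alpha:E^d\to\bF$, and its \emph{rank} is $\rk\alpha=-\log_p\E\chi(\alpha)$. Rank is subadditive, and does not increase when the arguments are composed with linear maps [\ref{lov}]. Two forms are \emph{$K$-close} if their difference has rank at most $K$. For a form $\alpha$ on $V^t$ we have
\begin{equation}\label{ranksample}
\E_{\phi\in V^w}\,p^{-\rk\phi^*\alpha}\le p^{-\rk\alpha}+p^{dt-w}.
\end{equation}
The \emph{components} of such a form are the $t^d$ forms on $V$ obtained by restricting each argument to one coordinate. A \emph{module} on $V$ is a space $M$ of forms on $V$ that is closed under permuting the arguments. We write $M_t$ for the space of forms on $V^t$ with all components in $M$.

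Polynomials are regarded as functions. The \emph{top form} of a polynomial $P$ of degree at most $d$ is the symmetric form
\[\partial P(y)=\sum_{I\subseteq[d]}(-1)^{d-|I|}P\Big(\sum_{i\in I}y_i\Big),\]
which vanishes exactly when $\deg P<d$. Thus $P(\Sigma y)-\partial P(y)$ is a sum of functions that each omit a variable, and
\[|\E\chi(P)|\le\nm{\chi(P)}_{U^d}=p^{-\rk\partial P/2^d}.\]
A \emph{cell} of a set of polynomials is a nonempty common level set. By Warning's theorem, a cell of $K$ polynomials of degree at most $d$ has density at least $p^{-dK}$.

We need four external results. The first is due to Janzer [\ref{jan}] and Mili\'cevi\'c [\ref{m19}].

\begin{theorem}\label{prank}
A form of rank at most $K$ is a sum of at most $K^C$ products of two multilinear maps, each depending on a proper subset of the arguments.
\end{theorem}

The second is the almost-periodicity theorem of Croot and Sisask, in the version of Schoen and Sisask [\ref{ss}].

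\begin{theorem}\label{ap}
Let $X,Y,S\subseteq E$, where $X$ and $Y$ have density at least $2^{-K}$. There is a subspace $W$ of codimension at most $K^C$ such that $\Pr_{x\in X,y\in Y}[x-y+z\in S]$ varies by at most $1/K$ as $z$ ranges over $W$.
\end{theorem}

The third combines the Balog-Szemer\'edi-Gowers theorem [\ref{gow}] with the Freiman-Ruzsa theorem of [\ref{ggmt}].

\begin{theorem}\label{pfr}
If $S\subseteq G$ and $\xi:S\to H$ respects at least $2^{-K}|G|^3$ additive quadruples, then $\xi$ agrees with an affine map at $2^{-K^C}|G|$ or more points.
\end{theorem}

The last is Mili\'cevi\'c's quasipolynomial version [\ref{m26}] of the structure theorem of Gowers and Mili\'cevi\'c [\ref{gm}] for Freiman multihomomorphisms. We do not use the inverse theorem with polynomial phases that is derived from it in high characteristic.

\begin{theorem}\label{mil}
Let $S\subseteq G_1\times\dots\times G_{d-1}$ have density at least $2^{-K}$. Suppose that $\xi:S\to H$ is the restriction of an affine map whenever all but one of its arguments are fixed. Then $\xi$ agrees with a multiaffine map on a set of density at least $2^{-K^C}$.
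\end{theorem}

\section{Grid Norms}

Let $M$ be a module on $V$, and let $u=(u_{i,l}:i\in[d],l\in[N])$ be an array of elements of $V^s$. For $v\in[N]^d$, write $u_v=(u_{1,v_1},\dots,u_{d,v_d})$. The array is \emph{isotropic} if $\alpha(u_v)=0$ for all $\alpha\in M_s$ and all $v$. This depends only on the $d$ subspaces of $V$ spanned by the rows. When the other rows are fixed, it confines the entries of one row to a common subspace. In particular, a random array is isotropic with probability at least $|M_s|^{-N^d}$. For $\Phi:(V^s)^d\to[0,\infty)$, define
\[\nm\Phi_{M,N}=\Big(\E_{x,u}\prod_{v\in[N]^d}\Phi(x+u_v)\Big)^{1/N^d},\]
where $x\in(V^s)^d$ is uniform and $u$ is a uniform isotropic array. H\"older's inequality, applied to each row in turn as in [\ref{hat}], gives
\begin{equation}\label{holder}
\E_{x,u}\prod_v\Phi_v(x+u_v)\le\prod_v\nm{\Phi_v}_{M,N}.
\end{equation}
Hence $\nm\cdot_{M,N}$ satisfies the triangle inequality and is at least the mean. It is clearly monotone and translation-invariant.

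For a function $F$ on $V^s$, put $\nm F_{M,N}=\nm{F\circ\Sigma}_{M,N}$. When $M=0$ we write $\nm F_{d,N}$; by (\ref{holder}) this is nondecreasing in both $d$ and $N$. If $A$ is an affine subspace of codimension $c$, then counting only the grids in $A$ gives
\begin{equation}\label{coset}
\nm F_{d,N}\ge p^{-cd/N}\nm{F|_A}_{d,N}.
\end{equation}

Call $\Phi$ a \emph{grid product} of functions $F_l$ on $V^t$, indexed by $l\in[N]^d$, if after a change of basis of $\bF^s$ in each argument we can write $y_i=(y_{i,1},\dots,y_{i,N},y_i')$, with $y_{i,j}\in V^t$, so that
\[\Phi(y)=\prod_lF_l\Big(\sigma_l(y_1',\dots,y_d')+\sum_iy_{i,l_i}\Big)\]
for some functions $\sigma_l$. An example is $G\circ\Sigma$, where
\begin{equation}\label{gp}
G(z)=\prod_lF_l\Big(zg_0+\sum_izg_{i,l_i}\Big)
\end{equation}
and the columns of all the $g_0,g_{i,j}\in(\bF^s)^t$ are linearly independent.

\begin{lemma}\label{block}
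If $\Phi$ is a grid product of the $F_l$ and $t$ divides $N'$, then $\nm\Phi_{M,N'}\le\prod_l\nm{F_l}_{M,sN'/t}$.
\end{lemma}
\begin{proof}
Regard the array defining $\nm\Phi_{M,N'}$ as an isotropic array with $sN'/t$ entries from $V^t$ in each row, of which $NN'$ are unprimed. We may add a common uniform shift to $x_{1,1},\dots,x_{1,N}$. Condition on $x$ and on the primed entries. What remains is a product of translates of the $F_l$ over a grid of side $NN'$, to which the proof of (\ref{holder}) applies; the common shift absorbs the translations. Now apply H\"older's inequality in the primed entries. Each resulting factor is a count over a subgrid of side $NN'$, which (\ref{holder}) bounds as required.
\end{proof}

An \emph{$(M,K)$-pattern} is a function $\pi$ on $(V^s)^d$ that is determined by the values of the forms in $M_s$ together with functions $\pi_1,\dots,\pi_d$, where $\pi_i$ omits $y_i$ and takes at most $2^K$ values. The next lemma is a counting relative of Shelah's cube lemma [\ref{she}].

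\begin{lemma}\label{select}
Let $s,\dim M\le K$ and $N\ge K^C$, and let $\pi$ be an $(M,K)$-pattern. If $\Phi(y)=\Phi_{\pi(y)}(y)$, then $\nm\Phi_{M,N}\le(1+1/K)\max_c\nm{\Phi_c}_{M,N}$.
\end{lemma}
\begin{proof}
If $u$ is isotropic and $\alpha\in M_s$, then $\alpha(x+u_v)$ is a sum of $d$ functions that each omit a coordinate of $v$. So there are at most $2^{K^CN^{d-1}}$ possible arrays $(\pi(x+u_v))_v$. Apply (\ref{holder}) to each of them.
\end{proof}

It follows that grid norms detect cells.

\begin{lemma}\label{cell}
Let $s,\dim M\le K$. Let $Z\subseteq V^s$ be a cell of at most $K$ polynomials of degree at most $d$, whose top forms are $K$-close to members of $M_s$. If $\E_ZF\ge2^{-K}$ and $N\ge K^C$, then $\nm F_{M,N}\ge(1-1/K)\E_ZF$.
\end{lemma}
\begin{proof}
Let $r=K^C$, and choose a linear map $h:\bF^r\to V^s$ at random. For $x\in V^s$, let $T(x)=\{\lambda:x+h\lambda\in Z\}$, and let $f(x)$ be the mean of $F(x+h\lambda)$ over $\lambda\in T(x)$, or zero if $T(x)$ is empty. For uniform $x$ the points $x+h\lambda$ are pairwise independent, so by Chebyshev's inequality we can fix $h$ with $\E f\ge(1-1/3K)\E_ZF$.

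Expand each defining polynomial $P(x+h\lambda)$ in $\lambda$. The constant coefficient is $P(x)$, and the others have degree less than $d$. By Theorem~\ref{prank}, it follows that $T(\Sigma y)$ is an $(M,K^C)$-pattern. For each fixed value of $T$, the formula for $f$ is zero or an average of translates of $F$. Lemma~\ref{select} now gives $\E f\le(1+1/3K)\nm F_{M,N}$.
\end{proof}

The next two lemmas move a grid norm down to a subspace and back up.

\begin{lemma}\label{down}
Let $\phi:U\to V$ be linear, and let $M$ and $M'$ be modules on $V$ and $U$ such that each member of $\phi^*M$ is $K$-close to a member of $M'$. Suppose that $t,N,\dim M,\dim M'\le K$, and that $F$ is a function on $V^t$ with $a=\nm F_{M,N}\ge2^{-K}$. Then, for all large $N'$, a proportion at least $2^{-K^C}$ of all $x\in V^t$ satisfy $\nm{F_{x,\phi}}_{M',N'}\ge4^{-1/N}a$.
\end{lemma}
\begin{proof}
Let $s=t(1+dN)$. For $z=(x,u)\in V^s$, write $z(v)=x+\Sigma u_v$ and $G(z)=\prod_vF(z(v))$. The $z$ with $u$ isotropic form a cell $Z$ of polynomials with top forms in $M_s$, and $\E_ZG=a^{N^d}$. Average $(G-a^{N^d}/2)1_Z$ over the cosets of $\phi U^s$. For a proportion $2^{-K^C}$ of all $z$, the set $\{g:z+\phi g\in Z\}$ is a cell on which $G_{z,\phi}$ has mean at least $a^{N^d}/2$. The function $G_{z,\phi}$ has the form (\ref{gp}), so Lemmas~\ref{cell} and~\ref{block} give
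\[\prod_v\nm{F_{z(v),\phi}}_{M',N'}\ge a^{N^d}/4.\]
Hence some $z(v)$ satisfies the conclusion. Each $z(v)$ is uniform when $z$ is, and the lemma follows.
\end{proof}

\begin{lemma}\label{up}
Let $t,N,\dim M\le K$ and $a,\eta\ge2^{-K}$. Let $w\ge K^C$, and let $N'\ge w^C$ be a multiple of $t$. Let $F$ be a function on $V^t$, and let $S$ be a set of $\phi\in V^w$ with $\nm{\phi^*F}_{\phi^*M,N}\ge a$. If $\nm{1_S}_{M,N'}\ge\eta$, then $\nm F_{M,wN'/t}\ge(\eta/4)^{1/N}a$.
\end{lemma}
\begin{proof}
Let $c(\phi)=(\phi^*\beta)_{\beta\in M}$. Its entries are polynomials in $\phi$ with top forms in $M_w$, so $c(\Sigma y)$ is an $(M,w^C)$-pattern. For each value $c$, let $G_c$ be the average of (\ref{gp}), with every $F_l=F$, over all $g_0$ and all arrays $g$ that are isotropic for $c$. Then $a^{N^d}1_S(\phi)\le G_{c(\phi)}(\phi)$. The choices with dependent columns have weight at most $p^{K^C-w}\le\eta a^{N^d}/4$. By Lemmas~\ref{select} and~\ref{block},
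\[\eta a^{N^d}\le2\big(\nm F_{M,wN'/t}^{N^d}+\eta a^{N^d}/4\big).\qedhere\]
\end{proof}

When $M=0$ we use the following version, most often with $t_0=0$.

\begin{corollary}\label{compose}
Let $t_0\le t\le K$, $a\ge2^{-K}$ and $w\ge K^C$. Let $S\subseteq V^w$ satisfy $\nm{1_S}_{d,N}\ge2^{-K}$. Suppose that, for each $\phi\in S$, a proportion at least $2^{-K}$ of all $x\in V^{t_0}\times\{0\}\subseteq V^t$ satisfy $\nm{F_{x,\phi}}_{d,K}\ge a$. Then $\nm F_{d,(wN)^C}\ge(1-1/K)a$.
\end{corollary}
\begin{proof}
Let $S'\subseteq V^{t_0+w}$ be the set of these pairs $\psi=(x,\phi)$. Averaging over translations of $x$ gives $\nm{1_{S'}}_{d,N}\ge2^{-2K}$. By (\ref{coset}), each $\psi\in S'$ has $\nm{\psi^*F}_{d,K^C}\ge(1-1/2K)a$. Apply Lemma~\ref{up}.
\end{proof}

\section{Lowering the Order}

We now exchange one row of a grid for a module of small dimension. The case of two rows is the sifting argument of [\ref{km}].

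\begin{lemma}\label{linear}
If $a=\nm F_{2,K}\ge2^{-K}$, then $F$ has mean at least $(1-1/K)a$ on an affine subspace of codimension at most $K^C$.
\end{lemma}
\begin{proof}
Let $N=6K$ and $\eps=1/N$. With probability at least $a^{N^2}/2$ over $x_1,\dots,x_N$, we have $\E_y\prod_lF(x_l+y)\ge2^{-1/N}a^N$. Compare consecutive partial products. We find $l$ and $x_1,\dots,x_{l-1}$ such that $\omega(y)=\prod_{j<l}F(x_j+y)$ has mean at least $a^N/2$, and
\[D(x)=\E_y\omega(y)F(x+y)/\E\omega\]
is at least $(1-\eps)a$ on a set of density $2^{-K^C}$. Let $S=\{D\ge(1-2\eps)a\}$. For $n=K^C$ we then have $\E D^n(1_S-1+\eps)\ge2^{-K^C}$. Now
\[(\E\omega)^nD(x)^n=\E_{z_1,\dots,z_n}\E_y\prod_j\omega(y+z_j)\prod_jF(x+y+z_j)\]
is an average of functions $\E_y1_Y(y)1_X(x+y)$. So there are sets $X,Y$ of density at least $2^{-K^C}$ with $\Pr_{x\in X,y\in Y}[x-y\in S]\ge1-\eps$. By Theorem~\ref{ap}, the set $S$ has density at least $1-2\eps$ on an affine subspace of codimension at most $K^C$. There $D$ has mean at least $(1-4\eps)a$, and $D$ is an average of translates of $F$.
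\end{proof}

For $H:E\to[-1,1]$ and $z\in(E^N)^{d-1}$, write
\[H_z(x)=\prod_{v\in[N]^{d-1}}H(x+z_{1,v_1}+\dots+z_{d-1,v_{d-1}}).\]
The next proof follows Gowers' treatment [\ref{gow}] of the case $N=2$.

\begin{lemma}\label{freq}
Let $N\le K$. There is a list of at most $2^{K^C}$ multiaffine maps $\xi:(E^N)^{d-1}\to E^*$ such that, for all but a proportion $2^{-K}$ of all $z$, every $\eta$ with $|\widehat{H_z}(\eta)|\ge2^{-K}$ equals $\xi(z)$ for a listed $\xi$.
\end{lemma}
\begin{proof}
Each $z$ has at most $2^{2K}$ such frequencies, so we can build the list greedily once we prove the following. If $S$ has density at least $2^{-K}$ and $|\widehat{H_z}(\xi(z))|\ge2^{-K}$ on $S$, then $\xi$ agrees with a multiaffine map on a set of density $2^{-K^C}$.

Fix all arguments but one, in such a way that $S$ has density at least $2^{-K^C}$ in the remaining variable $z\in E^N$. Then $H_z(x)=\prod_lf(x+z_l)$ for some $f$. Put $f_h(x)=f(x)f(x+h)$ and
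\[\kappa_h(z)=\E_x\prod_lf_h(x+z_l),\qquad u_h(z)=1_S(z)\chi(\xi(z)h).\]
Then $\E_{h,z}\kappa_hu_h\ge2^{-K^C}$. The Fourier coefficient of $\kappa_h$ at $(\eta_1,\dots,\eta_N)$ is $\prod_l\widehat{f_h}(\eta_l)$ if $\sum_l\eta_l=0$, and is zero otherwise. Those with a factor of modulus at most $\theta$ have squares summing to at most $N\theta^2$, and there are at most $\theta^{-2N}$ others. Thus
\[|\E_z\kappa_hu_h|\le\theta\sqrt N+\theta^{-2N}\nm{u_h}_{U^2}.\]
Taking $\theta=2^{-K^C}$ gives $\E_h\nm{u_h}_{U^2}^4\ge2^{-K^C}$. This average counts the additive quadruples respected by $\xi$, so Theorem~\ref{pfr} applies. We shrink $S$ in this way for each of the $d-1$ arguments in turn, and then apply Theorem~\ref{mil}.
\end{proof}

\begin{lemma}\label{lower}
Let $t\le K$, and let $F$ be a function on $V^t$ with $a=\nm F_{d+1,K}\ge2^{-K}$. There is a module $M$ of $d$-linear forms on $V$, with $\dim M\le K^C$, such that $\nm F_{M,N'}\ge(1-1/K)a$ for all large $N'$.
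\end{lemma}
\begin{proof}
Let $E=V^t$, $N=10K$ and $b=a^{N^{d-1}}$. Since $\E_z\nm{F_z}_{2,N}^{N^2}\ge b^{N^2}$, Lemma~\ref{linear} shows that, for a proportion $2^{-K^C}$ of all $z$, the function $F_z$ has mean at least $b/4$ on an affine subspace of codimension at most $r=K^C$. Expand this mean in Fourier coefficients, and keep only the equations spanned by frequencies whose coefficients have modulus at least $p^{-r}b/8$. The mean remains at least $b/8$.

By Lemma~\ref{freq} and the pigeonhole principle, there are a set $S$ of density $\sigma\ge2^{-K^C}$, linear maps $\xi(z):E\to\bF^r$ depending multiaffinely on $z$, and vectors $c(z)$, such that $F_z$ has mean at least $b/8$ on $A_z=\{x:\xi(z)x=c(z)\}$ for each $z\in S$. Let $T$ be spanned by $r$ random vectors of $E$. At the cost of a factor $4$ in $\sigma$, we may fix $T$ and assume that $\xi(z)T=\xi(z)E$ on $S$.

Let $N_1=K^C$, and let $x\in E^{N_1}$ be uniform. For $z\in S$, choose $\tau_l\in T$ with $x_l+\tau_l\in A_z$, depending only on $\xi(z)x_l$, $\xi(z)|_T$ and $c(z)$. The points $x_l+\tau_l$ are independent and uniform in $A_z$, so
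\[\E_{z,x}1_S(z)\prod_lF_z(x_l+\tau_l)\ge\sigma(b/8)^{N_1}.\]
Let $M$ be generated by the components of the $d$-linear parts of the maps $(z,x)\mapsto\xi(z)x_l$. Then $1_S(z)$ and the $\tau_l$ form an $(M,K^C)$-pattern in the $d$ variables $z_1,\dots,z_{d-1},x$. For fixed $\tau$, the product is a grid product, once the short rows are padded with factors equal to $1$. By Lemmas~\ref{select} and~\ref{block}, the left side is at most $2\nm F_{M,N'}^{N^{d-1}N_1}$ for all large $N'$. The lemma follows when $N_1$ is large enough.
\end{proof}

Repeating this step shows that a large grid norm comes from boxes. For a given $w$, define $\bar F$ on $V^t\times V^w$ by $\bar F(x,\phi)=\E F_{x,\phi}$.

\begin{lemma}\label{boxes}
If $t,w\le K$ and $a=\nm F_{d,K}\ge2^{-K}$, then $\nm{\bar F}_{d,K^C}\ge(1-1/K)a$.
\end{lemma}
\begin{proof}
Let $\eps=1/4K$. For $d=2$, take an affine subspace $A$ from Lemma~\ref{linear} with $\E_AF\ge(1-\eps)a$. The pairs $(x,\phi)$ whose box lies in $A$ form an affine subspace of codimension at most $K^C$, on which $\bar F$ has mean $\E_AF$. Now use (\ref{coset}).

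To pass from $d$ to $d+1$, take $M$ from Lemma~\ref{lower}, and let $S=\{\phi\in V^{w'}:\phi^*M=0\}$. By Lemma~\ref{down}, each $\phi\in S$ has $\nm{F_{x,\phi}}_{d,K^C}\ge(1-2\eps)a$ for a proportion $2^{-K^C}$ of all $x$. For these $x$, induction gives $\nm{\bar F_{(x,0),\phi}}_{d,K^C}\ge(1-3\eps)a$. These bounds do not depend on $w'$, which we now take to be $K^C$. The set $S$ is a cell of polynomials of degree less than $d+1$, so $\nm{1_S}_{d+1,K^C}\ge\frac12$ by Lemma~\ref{cell}. Apply Corollary~\ref{compose} with $d+1$ rows.
\end{proof}

\section{Regular Systems}

This section shows that modules found separately on many small subspaces can be replaced by a single module on the whole space, with little increase in dimension.

For a form $\alpha$, an \emph{$\alpha$-dual function} is a function $x\mapsto\E[\chi(\alpha(y))b(y)\mid\Sigma y=x]$, where $b$ is a cylinder function. Let $[H]_\alpha$ be the maximum of $|\E Hg|$ over all $\alpha$-dual functions $g$. Call $\alpha$ \emph{$\delta$-relevant} to $F$ if $\max([F]_\alpha,[1]_\alpha)\ge\delta$.

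\begin{lemma}\label{dual}
Let $H:E\to[-1,1]$.
\begin{enumerate}[(i)]
\item We have $[H]_\alpha\le\nm H_{U^{d+1}}$.
\item If $g$ is $\beta$-dual and $\phi$ is linear, then $[\phi^*g]_\alpha\le p^{-\rk(\alpha+\phi^*\beta)/2^d}$.
\item If $[H]_\alpha\ge2^{-K}$, then $\alpha$ is $K^C$-close to each of its permutations.
\item If $\nm H_{U^{d+1}}\ge2^{-K}$, then $[H]_\alpha\ge2^{-K^C}$ for some $\alpha$.
\end{enumerate}
\end{lemma}
\begin{proof}
Replacing $y_d$ by $y_d+y_{d+1}$ turns $\chi(\alpha)b$ into a cylinder function of $d+1$ variables, which gives (i). For (ii), the function $g(\Sigma y)=\E_{\Sigma z=0}\chi(\beta(y+z))b(y+z)$ is $\chi(\beta(y))$ times an average of cylinder functions; apply the Cauchy-Schwarz inequality $d$ times. For (iii), let $g$ attain $[H]_\alpha$, and let $\alpha'$ be a permutation of $\alpha$. The conjugate of $g$ is $(-\alpha')$-dual, so $2^{-2K}\le\E|g|^2\le[g]_{-\alpha'}$, and (ii) applies.

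For (iv), Lemma~\ref{freq} with $N=2$ gives a multiaffine $\xi$ with $\E_z|\widehat{H_z}(\xi(z))|\ge2^{-K^C}$. Fix the $z_{i,2}$, and remove the modulus with a phase depending on $z$. In the variables $z_{1,1},\dots,z_{d-1,1},x$, this is a correlation of the required kind.
\end{proof}

\begin{lemma}\label{drop}
Let $t,N,\dim M\le K$ and $a=\nm F_{M,N}\ge2^{-K}$. Let $M'\subseteq M$ be a module such that $M'_t$ contains every member of $M_t$ that is $2^{-K^C}$-relevant to $F$. Then $\nm F_{M',N}\ge2^{-1/N}a$.
\end{lemma}
\begin{proof}
For a family $(\alpha_v)$ of members of $M_t$, consider
\[\E_{x,u}\Big(\prod_vF(x+\Sigma u_v)-\tfrac12a^{N^d}\Big)\prod_v\chi(\alpha_v(u_v)),\]
where $u$ ranges over all arrays. Summing over all families detects isotropy, so the sum is at least $\frac12a^{N^d}$. Fixing $x$ and the entries outside $u_v$ shows that each term has modulus at most $[F]_{\alpha_v}+[1]_{\alpha_v}$, for every $v$. Hence the sum over the families in $M'_t$ is nonnegative, as required.
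\end{proof}

A \emph{system} on $V$ is a space $\cP$ of polynomials on $V^d$, of degree at most $d$ and vanishing at $0$, that is closed under the substitutions $y\mapsto yg$ by $d\times d$ matrices. Let $\cP_s$ be the span of the polynomials $P(yg)$ on $V^s$, where $P\in\cP$ and $g$ is an $s\times d$ matrix. Its dimension is at most $(sd+1)^d\dim\cP$. Let $M(\cP)$ be the module generated by the components of the top forms of $\cP$, so that the top forms of $\cP_s$ lie in $M(\cP)_s$.

The system is \emph{$R$-regular} if each member is linear or has a top form of rank at least $R$. It is \emph{$R$-pure} if, moreover, its only linear member is zero. A polynomial of degree at most $d$ on $V^s$ is a linear combination of its restrictions to sets of at most $d$ coordinates. So both properties pass to every $\cP_s$. For the same reason, a polynomial $Q$ on $V^s$ with $\deg Q\le d$ and $Q(0)=0$ lies in $\cP_s$ for the system \emph{generated} by $Q$, which is spanned by the polynomials $Q(yg)$ on $V^d$.

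If $\cP$ is $R$-regular, then $|\E\chi(Q)|\le p^{-R/2^d}$ for each nonzero $Q\in\cP_s$. Hence each cell of $\cP_s$ has density within $p^{-R/2^d}$ of $1/|\cP_s|$.

In the next three lemmas, $t\le K$ and $w\ge K^C$, the system $\cP$ is $w^C$-regular with $\dim\cP\le K$, and $F$ is a function on $V^t$. Let $Z$ be the cell of $\cP_w$ containing $\phi_0$, let $g:\bF^s\to\bF^w$ be injective, and let $|f|\le1$. Then, with an error of at most $p^{-w}$,
\begin{equation}\label{marg}
\E_{\phi\in Z}f(\phi g)\approx\sum_{Q\in\cP_s}\E_{y\in V^s}f(y)\chi(Q(y)-Q(\phi_0g)).
\end{equation}
To see this, change basis so that $\phi=(y,z)$ with $y=\phi g$, and expand $1_Z$ as an average of phases. The polynomials that do not depend on $z$ give the right side. For any other $Q$, the polynomial $Q(y,z)-Q(y,z')$ is a nonzero member of $\cP_{2w-s}$, so $\E_y|\E_z\chi(Q)|^2$ is negligible.

\begin{lemma}\label{incell}
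For each cell $Y$ of $\cP_t$ there is a cell $Z$ of $\cP_w$ such that, for at least $\frac9{10}$ of all $\phi\in Z$, the function $\phi^*F$ has mean at least $\E_YF-2^{-K}$ on a box of codimension $t$.
\end{lemma}
\begin{proof}
Take $y_0\in Y$, and let $Z$ contain $(y_0,0)$. Write $\phi=(x,h)\in V^t\times V^{w-t}$. By (\ref{marg}), the mean of $\bar F(x,h)$ on $Z$ is $\E_YF$ and its second moment is
\[\sum_{Q\in\cP_{2t}}\E_{y,y'}F(y)F(y')\chi(Q(y,y')-Q(y_0,y_0)),\]
up to errors of $p^{-w/2}$. If $Q(y,y')\ne Q(y,0)+Q(0,y')$, two applications of the Cauchy-Schwarz inequality bound the fourth power of its term by $|\E\chi(Q')|$ for a nonzero $Q'\in\cP_{4t}$. The other terms sum to $(|\cP_t|\E F1_Y)^2$. So the variance is $O(p^{-w/2})$, and Chebyshev's inequality applies.
\end{proof}

\begin{lemma}\label{list}
Let $Z$ be a cell of $\cP_w$. There is a list of at most $2^{K^C}$ forms on $V^t$ such that, for all but a proportion $2^{-K}$ of all $\phi\in Z$, each form that is $2^{-K}$-relevant to $\phi^*F$ is $K^C$-close to $\phi^*\beta$ for a listed $\beta$.
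\end{lemma}
\begin{proof}
We decompose $F$ as in [\ref{tw}]. Choose $B$, $1/\delta$ and $1/\gamma$ of the form $2^{K^C}$, each large in terms of the previous ones. Let $\rho$ be the even function with $\rho(0)=0$ and $\rho'(x)=\min(x,B)$ for $x\ge0$. Start with $H=F$. While $\nm{\rho'(H)}_{U^{d+1}}>\delta$, Lemma~\ref{dual}(iv) gives the real part $g$ of a dual function with $\E\rho'(H)g\ge\gamma$. Replacing $H$ by $H-\gamma g$ lowers $\E\rho(H)$ by at least $\gamma^2/2$. After at most $\gamma^{-2}$ steps we have
\[F=\gamma\sum_jg_j+H_1+H_2,\]
where $H_1=\rho'(H)$ satisfies $|H_1|\le B$ and $\nm{H_1}_{U^{d+1}}\le\delta$, while $|H_2|\le2/\gamma$ and $\E|H_2|\le\E\rho(H)/B\le1/B$.

A phase of degree at most $d$ is a cylinder function of the $d+1$ directions of a cube. So (\ref{marg}) gives
\begin{align*}
\E_{\phi\in Z}\nm{\phi^*H_1}_{U^{d+1}}^{2^{d+1}}&\le|\cP_{(d+2)t}|B^{2^{d+1}}\delta+p^{-w/2},\\
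\E_{\phi\in Z}\E|\phi^*H_2|&\le|\cP_t|/B+p^{-w/2}.
\end{align*}
By Markov's inequality and Lemma~\ref{dual}(i), outside the permitted exceptional set we have $[\phi^*(H_1+H_2)]_\alpha\le2^{-K-1}$ for every $\alpha$. If $\alpha$ is relevant, then either $[1]_\alpha$ or some $[\phi^*g_j]_\alpha$ is at least $\gamma2^{-K-1}$. By Lemma~\ref{dual}(ii), it suffices to list zero, the forms defining the $g_j$, and their negatives.
\end{proof}

\begin{lemma}\label{lift}
Let $Z$ be a cell of $\cP_w$, let $r,N\le K$, and let $a\ge2^{-K}$. Suppose that a proportion at least $2^{-K}$ of all $\phi\in Z$ have a module $M_\phi$ on $\bF^w$ with $\dim M_\phi\le r$ and $\nm{\phi^*F}_{M_\phi,N}\ge a$. Then there are a module $M$ on $V$ and an integer $N'\in[w,w^C]$ with
\[\dim M\le\dim M(\cP)+d!\,r\quad\text{and}\quad\nm F_{M,N'}\ge16^{-1/N}a.\]
If $\cP=0$, then moreover $M$ has a subspace of codimension at most $r$ whose members have rank at most $K^C$.
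\end{lemma}
\begin{proof}
By Lemma~\ref{drop}, at the cost of a factor $2^{-1/N}$, we may assume that $M_\phi$ has a basis $\beta_1,\dots,\beta_{r'}$ of permuted components of $2^{-K^C}$-relevant forms. Apply Lemma~\ref{list} with $K^C$ in place of $K$, and then the pigeonhole principle. We obtain fixed forms $\gamma_1,\dots,\gamma_{r'}$ on $V$, and a set $S$ of density $2^{-K^C}$ in $Z$ on which each $\beta_j$ is $K^C$-close to $\phi^*\gamma_j$. We may also assume that, for each permutation $\sigma$ of the arguments, the coefficients in $\beta_j^\sigma=\sum_ic_{ij}^\sigma\beta_i$ are constant on $S$.

Let $M$ be generated by $M(\cP)$ and the $\gamma_j$. Lemma~\ref{down}, applied to the identity map, gives $\nm{\phi^*F}_{\phi^*M,N_1}\ge8^{-1/N}a$ for $\phi\in S$, where we take $N_1=K^C$ to be large. Lemma~\ref{cell} gives $\nm{1_S}_{M,N_2}\ge|S|/2|Z|$ for $N_2\ge w^C$. Lemma~\ref{up} now yields the first assertion.

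The forms $\gamma_j^\sigma-\sum_ic_{ij}^\sigma\gamma_i$ have pullbacks of rank at most $K^C$ for all $\phi\in S$. If $\cP=0$, then they span a subspace of codimension at most $r$ in $M$, and by (\ref{ranksample}) they have rank at most $K^C$.
\end{proof}

\section{Stability}\label{stabsec}

A function $F$ on $V^t$ is \emph{$(d,K)$-stable} if there is a box $B$ of codimension at most $t$ with $\nm F_{d,K}\le(1+1/K)\E_BF$. The following is our regularity theorem.

\begin{theorem}\label{stable}
Let $t\le K$ and $w\ge K^C$, and let $F:V^t\to[2^{-K},1]$. The set $S$ of all $\phi\in V^w$ for which $\phi^*F$ is $(d,K)$-stable satisfies $\nm{1_S}_{d,w^C}\ge\frac12$.
\end{theorem}

The \emph{span} of a box $B=x+W^t$ is the subspace $X$ spanned by $W$ and the entries of $x$. If $G\ge0$ is invariant under changes of basis of $\bF^t$, then
\begin{equation}\label{span}
\E_BG\le4\,\E_{X^t}G,
\end{equation}
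because the tuples that span $X/W$ form a single orbit, which has density at least $\frac14$ in $(X/W)^t$.

The proof of Theorem~\ref{stable} is by induction on $d$.

\begin{lemma}\label{base}
Theorem~\ref{stable} holds for $d=2$.
\end{lemma}
\begin{proof}
Let $\eps=1/10K$, $N=100K$ and $r=K^C$. Choose a box $B$ maximizing $(1+\eps)^{-\codim(B)/r}\E_BF$. Let $a=\E_BF$, and let $X$ be the span of $B$, so $\codim X\le K^C$. An affine subspace of codimension $c$ in $X^t$ is a disjoint union of boxes of codimension at most $ct$. So Lemma~\ref{linear} and maximality give $\nm{F|_{X^t}}_{2,N}\le(1+3\eps)a$.

Let $\phi\in X^w$ be uniform. Then $\E\nm{\phi^*F}_{2,N}^{N^2}\le((1+3\eps)a)^{N^2}+p^{3tN-w}$, so $\nm{\phi^*F}_{2,N}\le(1+5\eps)a$ with probability at least $0.9$. By Chebyshev's inequality, with probability at least $0.9$ the preimage of $B$ is a box of codimension at most $t$ on which $\phi^*F$ has mean at least $(1-\eps)a$. Thus $S$ has density at least $0.8$ in $X^w$, and (\ref{coset}) applies.
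\end{proof}

In the next two lemmas we assume Theorem~\ref{stable} for the given $d$.

\begin{lemma}\label{pure}
Let $\cP$ be a system on $V$ with $\dim\cP\le K$, and let $w\ge K^C$. The set $S$ of all $\phi\in V^w$ for which $\phi^*\cP$ is $K$-pure satisfies $\nm{1_S}_{d,w^C}\ge\frac12$.
\end{lemma}
\begin{proof}
Let $t=K^C$ and $L=w^C$, and define $F(\psi)=100^{-\dim\psi^*\cP}$ on $V^t$. By Theorem~\ref{stable} and Corollary~\ref{compose}, it suffices to prove that $\nm{1_S}_{d,L}\ge\frac34$ when $F$ itself is $(d,L)$-stable. Let $B=x+W^t$ witness this, let $X$ be its span, and let $j$ be the dimension of the restriction $\cP|_W$.

A nonzero polynomial of degree at most $d$ is nonzero at a proportion at least $2^{-d}$ of all points. So a uniform $\psi\in X^t$ has $\dim\psi^*\cP\ge j$, except with probability $p^K(1-2^{-d})^{\lfloor t/d\rfloor}\le100^{-K}$. By (\ref{span}) and stability, $\nm F_{d,L}\le16\cdot100^{-j}$.

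Suppose that some nonzero $Q\in\cP|_W$ has $\rk\partial Q\le5K$. The set $\{\psi\in W^t:\psi^*Q=0\}$ is a cell of $K^C$ polynomials with top forms of rank at most $5K$, and $F\ge100^{1-j}$ there. Lemma~\ref{cell} and (\ref{coset}) give $\nm F_{d,L}\ge25\cdot100^{-j}$, a contradiction. So $\cP|_W$ is $5K$-pure. By (\ref{ranksample}), the set $S$ has density at least $0.9$ in $W^w$, and (\ref{coset}) completes the proof.
\end{proof}

Given $t$ and $R$, call a system \emph{admissible} if it is $R$-regular and its linear members form a space of dimension at most $dt$. For $\psi\in V^w$, let $F^{(m)}(\psi)$ be the largest mean of $\psi^*F$ on a cell of $\cP_t$, over all admissible systems $\cP$ on $\bF^w$ with $\dim M(\cP)\le m$. The next lemma converts a module into such cells. It is essential that $m$ does not increase, and that $w$ does not depend on $L$.

\begin{lemma}\label{convert}
Let $t,m\le K$ and $F:V^t\to[2^{-K},1]$. Let $N,R\ge K^C$ and $w\ge2R$. Let $M$ be a module on $V$, and suppose that $w,N,\dim M\le L$. If $M$ has a subspace of codimension at most $m$ whose members have rank at most $L$, then $\nm{F^{(m)}}_{d,L^C}\ge(1-1/K)\nm F_{M,N}$.
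\end{lemma}
\begin{proof}
Let $a=\nm F_{M,N}$ and $\eps=1/10K$. Let $R'$ be a large power of $L$, and let $w'$ be a large power of $R'$. Let $\cA$ be the span of the members of $M_t$ that are $2^{-L^C}$-relevant to $F$. Regard $M_t$ and $\cA$ as modules on the space $V^t$. Lemma~\ref{drop}, for tuples of length one, gives $\nm F_{\cA,N}\ge(1-\eps)a$.

Let $S$ be the set of $\phi\in V^{w'}$ for which there is an $R'$-pure system $\cP$ on $\bF^{w'}$ such that $\dim M(\cP)\le m$ and every member of $\phi^*\cA$ is the top form of a member of $\cP_t$.

\begin{claim}\label{integrate}
$\nm{1_S}_{d,L^C}\ge\frac14$.
\end{claim}
\begin{subproof}
View the members of $M$ as polynomials on $V^d$, and let $\mathcal Q$ be the system they generate. Consider a tuple $\rho$ for which $\rho^*\mathcal Q$ is $R'$-pure. Since $\rk\partial\beta\le d!\rk\beta$, every nonzero member of $\rho^*M$ or $\rho^*M_t$ has rank at least $R'/d!$. Hence $\dim\rho^*M\le m$, and by Lemma~\ref{dual}(iii) every $\alpha\in\rho^*\cA$ is symmetric.

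If $p\le d$, then $\alpha(x,\dots,x,y_{p+1},\dots,y_d)$ is additive in $x$, so has degree less than $d$. It lies in some $(\rho^*\mathcal Q)_s$, so it vanishes by purity. Thus, in a basis, the entry $\alpha_e$ of $\alpha$ at a multi-index $e$ is zero unless every $e_i<p$. It follows that $\alpha$ is the top form of $\sum_e\alpha_ex^e/e!$, where the sum is over these $e$.

Take such a polynomial for each member of a basis of $\rho^*\cA$. They generate a system whose module lies in $\rho^*M$. Lemma~\ref{pure}, applied to this system, gives $\nm{\rho^*1_S}_{d,L^C}\ge\frac12$. Now apply Lemma~\ref{pure} to $\mathcal Q$, with tuples $\rho$ of sufficiently large length $L^C$, and use Corollary~\ref{compose}.
\end{subproof}

Fix $\phi\in S$ and its system $\cP$. Let $\cB$ be the space of top forms of $\cP_t$. By purity, $|\cB|=|\cP_t|$, and both this and $|\cP|$ are at most $2^{K^C}$. By Lemma~\ref{down}, for a proportion $2^{-L^C}$ of all $x$, the function $H=F_{x,\phi}$ satisfies $\nm H_{\cB,N_1}\ge(1-2\eps)a$, where $L\le N_1\le L^C$. These bounds do not depend on $R'$ or $w'$. Fix such an $x$.

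If $u$ is isotropic for $\cB$ and $P\in\cP_t$, then $P(y+\Sigma u_v)$ is a sum of functions that each omit a coordinate of $v$. So the points $y+\Sigma u_v$ can be distributed among the cells of $\cP_t$ in at most $|\cB|^{dN_1^{d-1}}$ ways. Isotropy has probability at least $|\cB|^{-N_1^d}$, so (\ref{holder}) gives a cell $Y$ of $\cP_t$ with
\[\nm H_{\cB,N_1}\le|\cB|^{1+d/N_1}\nm{H1_Y}_{d,N_1}.\]
Let $G=\overline{H1_Y}$, defined on tuples $\psi$ of length $t+(w-t)$. By Lemma~\ref{boxes} we have $\nm G_{d,N_2}\ge(1-4\eps)a/|\cB|$, where $N_2\le L^C$ is again independent of $R'$ and $w'$.

Let $I$ be the set of $\psi$ such that $\rk\psi^*\partial P<R$ for some nonzero $P\in\cP$. For $\alpha=\partial P$ we have
\[p^{-\rk\psi^*\alpha}=\E_g\chi(\alpha(\psi g_1,\dots,\psi g_d))\le\delta+f(\psi),\]
where $\delta=p^{d^2-w}$, and $f$ is the real part of the contribution of those $g$ with independent columns. Each such $g$ gives a polynomial in $\psi$ whose top form has rank at least $R'$, so $\nm f_{U^d}\le p^{-R'/2^d}$. Expanding the product that defines the grid norm now gives $\nm{\delta+f}_{d,N_2}\le2\delta$. Therefore
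\[\nm{1_I}_{d,N_2}\le2\delta p^R|\cP|\le\eps a/|\cB|.\]

If $\psi\notin I$, then $\psi^*\cP$ and the first $t$ coordinate functionals of $\bF^w$ generate an admissible system. The box over which $G(\psi)$ averages meets the preimage of $Y$ in a cell of this system, which has relative density at most $(1+\eps)/|\cB|$ in the box. So
\[G(\psi)\le(1+\eps)|\cB|^{-1}F^{(m)}((x,0)+\phi\psi).\]
The triangle inequality gives $\nm{(F^{(m)})_{(x,0),\phi}}_{d,N_2}\ge(1-6\eps)a$. The lemma follows from \ref{integrate} and Corollary~\ref{compose}.
\end{proof}

Together with Lemma~\ref{base}, the next lemma proves Theorem~\ref{stable}.

\begin{lemma}
If Theorem~\ref{stable} holds for $d$, then it holds for $d+1$.
\end{lemma}
\begin{proof}
Let $F$ be given, and let $S\subseteq V^w$ be the set of $\phi$ for which $\phi^*F$ is $(d+1,K)$-stable. Let $\eps=1/100K$. By Lemma~\ref{lower}, there are $r,N\le K^C$, with $N\ge4/\eps$, such that each pullback $F'$ of $F$ has a module $M$ with
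\begin{equation}\label{step}
\dim M\le r\quad\text{and}\quad\nm{F'}_{M,N}\ge(1-\eps)\nm{F'}_{d+1,K}.
\end{equation}
Choose $R,w_1,L,w_2$ so that each term of the sequence $w,R,w_1,L,w_2$ is a sufficiently large power of its predecessor. Let $\theta=(1-\eps)^{1/(d!\,r)}$, and define $F^+:V^{w_1}\to[2^{-K},1]$ by
\[F^+=\max_{m\ge0}\theta^mF^{(m)}.\]

\begin{claim}\label{dich}
Each $\psi\in V^{w_1}$ satisfies one of the following.
\begin{enumerate}[(a)]
\item $\nm{\psi^*1_S}_{d+1,R}\ge\frac34$.
\item There are a module $M$ on $\bF^{w_1}$ with $\dim M\le K^C$, and an integer $N'\in[w,R]$, such that $\theta^{\dim M}\nm{\psi^*F}_{M,N'}\ge(1+1/2K)F^+(\psi)$.
\end{enumerate}
\end{claim}
\begin{subproof}
Let $m$, a system $\cP$ and a cell $Y$ attain $F^+(\psi)=\theta^ma$, where $a=\E_Y\psi^*F$. Since $\theta^m\ge2^{-K}$, we have $m\le K^C$ and $\dim\cP\le d^dm+dt\le K^C$. By Lemma~\ref{incell} there is a cell $Z$ of $\cP_w$ such that, for $\frac9{10}$ of all $\phi\in Z$, the function $(\psi\phi)^*F$ has mean at least $(1-\eps)a$ on a box of codimension $t$.

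If $\psi\phi\in S$ for at least $\frac45$ of all $\phi\in Z$, then (a) holds by Lemma~\ref{cell} with $d+1$ rows. Otherwise at least $\frac1{10}$ of them have
\[\nm{(\psi\phi)^*F}_{d+1,K}\ge(1+1/K)(1-\eps)a.\]
By (\ref{step}) and Lemma~\ref{lift}, there are $M$ and $N'$ with $\dim M\le m+d!\,r$ and $\nm{\psi^*F}_{M,N'}\ge(1+1/K)(1-\eps)^3a$. This gives (b).
\end{subproof}

\begin{claim}\label{last}
If $F^+$ is $(d,L)$-stable, then $\nm{1_S}_{d+1,L}\ge0.6$.
\end{claim}
\begin{subproof}
Let $\Lambda=\nm{F^+}_{d,L}$. Take a box witnessing stability, and let $X$ be its span, so $\codim X\le w_1$. We have $F^+\ge(1-2\eps)\Lambda$ on a proportion at least $\eps2^{-K}$ of the box. By (\ref{span}), this also holds on a proportion at least $\eps2^{-K-2}$ of $X^{w_1}$. If half of these tuples satisfy (a), the claim follows from Corollary~\ref{compose} and (\ref{coset}).

Otherwise, a proportion at least $2^{-R}$ of $X^{w_1}$ consists of such tuples that satisfy (b) with the same $N'$ and the same $m=\dim M$. Let
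\[a=(1+1/2K)(1-2\eps)\theta^{-m}\Lambda.\]
Apply Lemma~\ref{lift} in $X$, with $\cP=0$ and with $R$ in place of $K$. It gives a module $M$ on $X$ with $\nm{F|_{X^t}}_{M,N''}\ge(1-\eps)a$, where $w_1\le N''\le w_1^C$. This module has a subspace of codimension at most $m$ whose members have rank at most $R^C$. By Lemma~\ref{convert} and (\ref{coset}), we have $\nm{F^{(m)}}_{d,L}\ge(1-3\eps)a$. Hence
\[\Lambda\ge\theta^m\nm{F^{(m)}}_{d,L}\ge(1+1/2K)(1-5\eps)\Lambda,\]
a contradiction.
\end{subproof}

The definitions of $F^+$ and $S$ commute with pullback. So \ref{last} shows that $\nm{\rho^*1_S}_{d+1,L}\ge0.6$ for every $\rho\in V^{w_2}$ such that $\rho^*F^+$ is $(d,L)$-stable. Apply Theorem~\ref{stable} for $d$ to $F^+$, and then Corollary~\ref{compose} with $d+1$ rows.
\end{proof}

From now on, vector spaces are over $\bF_q$, where $q=p^e$, and constants may depend on $q$.

\begin{corollary}\label{stableq}
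Let $t\le K$ and $\dim V\ge K^C$, and let $F:V^t\to[2^{-K},1]$. There are subspaces $W\subseteq X\subseteq V$ and a tuple $x\in X^t$ with $\dim W\ge K$ and $\dim(X/W)\le et$, such that
\[\nm{F|_{X^t}}_{d,K}\le(1+1/K)\,\E_{x+W^t}F.\]
\end{corollary}
\begin{proof}
Write $V=V_0\otimes_{\bF_p}\bF_q$, so that $V^t=V_0^{et}$, and apply Theorem~\ref{stable} in $V_0$ with $w=K^C$. The set $S$ has density at least $2^{-w^C}$, so it contains an injective map. Tensor its image, and the subspace defining its box, with $\bF_q$.
\end{proof}

\section{Affine Subspaces}\label{countsec}

We first show that upper bounds on grid norms determine the number of copies of a pattern. For three points this is the `unbalancing' step of [\ref{km}]. Here we obtain it from H\"older's inequality for vector-valued functions.

\begin{lemma}\label{count}
For each $d\ge2$ there exists $\eps>0$ with the following property. Let $e_0,\dots,e_d\in\bF_q^k$ be nonzero and pairwise non-parallel, and let $\dim W\ge k$. Let $f_0,\dots,f_d:W\to[0,2^K]$ have mean $1$. Suppose that $\nm{f_i}_{d,N}\le1+\eps$ for all $i\ge1$, where $N\ge K/\eps$ is even. Then $\E_{\psi\in W^k}\prod_if_i(\psi e_i)\ge\frac12$.
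\end{lemma}
\begin{proof}
Give $W$ the structure of an extension field of $\bF_q$, and choose linear maps $\lambda_j:\bF_q^k\to W$ with kernels $\langle e_j\rangle$. Substitute $\psi=\psi_0+\sum_{j=0}^dy_j\lambda_j$, and fix $\psi_0$. Then $\psi e_i$ omits $y_i$ and involves every other $y_j$ with a nonzero coefficient. We abbreviate $f_i(\psi e_i)$ to $f_i$.

Let $g_i=(1,f_i)/\sqrt2\in\mathbb R^2$, let $O$ be an orthogonal matrix, and let $\Theta=\langle g_{d-1},Og_d\rangle$. For $0\le j<d$, take $N$ copies of each of $y_0,\dots,y_{j-1}$, and let $T_j$ be the expectation of the product of $f_j\cdots f_{d-2}\Theta$ over all $N^j$ choices of copies. For $j\le d-2$, the product of the copies of $f_j$ omits $y_j$, is at most $2^{KN^j}$, and has mean at most $(1+\eps)^{N^j}$ by (\ref{holder}). H\"older's inequality therefore gives
\[|T_j|\le(1+\eps)^{2N^j}T_{j+1}^{1/N}.\]
Next, $T_{d-1}$ is the expected inner product of $\E_{y_d}\bigotimes g_{d-1}$ with an orthogonal image of $\E_{y_{d-1}}\bigotimes g_d$. The expected squared length of each vector is an average of products of $N^{d-1}$ factors $\frac12(1+f_if_i')$, where the prime indicates a second copy of the averaged variable. By (\ref{holder}), it is at most $(1+\eps)^{2N^{d-1}}$. Thus $|T_0|\le(1+\eps)^{2d}$.

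For $a,b\in\{0,1\}$, let $\Lambda_{ab}=\E_\psi f_0\cdots f_{d-2}f_{d-1}^af_d^b$. Averaging over $\psi_0$ and maximizing over reflections $O$ gives
\[(\Lambda_{00}-\Lambda_{11})^2+(\Lambda_{01}+\Lambda_{10})^2\le4(1+\eps)^{4d}.\]
We now show that $\Lambda_{11}\to1$ uniformly as $\eps\to0$, by induction on the number of nonconstant functions among $f_1,\dots,f_d$. If there is at most one, then $\Lambda_{11}=1$ by pairwise independence. Otherwise, reorder so that $f_{d-1}$ and $f_d$ are nonconstant. The other three averages tend to $1$ by induction, so the inequality shows that $\Lambda_{11}$ does too.
\end{proof}

We colour a nonzero vector with the colour of the point that it spans.

\begin{theorem}\label{affine}
For all $q$ and $k$ there is an integer $D\ge2$ with the following property. Let $c_0$ be a colouring of $\PG(k-1,q)$, let $u\ge2$, and let $c$ be a $c_0$-free colouring of the points of a space $V$ with $\dim V\ge u^D$. Then some $u$-dimensional affine subspace of $V$ avoids $0$ and omits a colour of $c_0$.
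\end{theorem}
\begin{proof}
Suppose not. Then each colour of $c_0$ has density at least $q^{-u}/2$ in every affine subspace of dimension greater than $u$. Let $e_1,\dots,e_m$ represent the points of $\PG(k-1,q)$. Let $G_j$ be the set of $\psi\in V^k$ such that $\psi e_i$ is nonzero and has colour $c_0(e_i)$ for all $i\le j$. We find integers $n_j\le u^{O(1)}$ such that every $n_j$-dimensional subspace contains the image of an injective member of $G_j$. For $j=m$ this is a contradiction.

Take $n_0=k$, and suppose that $n_j$ is given. Averaging over $n_j$-dimensional subspaces shows that $G_j$ has density at least $\gamma=q^{-kn_j}/4$ in $X^k$ whenever $\dim X\ge n_j$. Let $K$ be an even integer that is a large power of $2un_j$, and let $d=\max(j,2)$. Apply Corollary~\ref{stableq} to $\max(1_{G_j},\gamma/K)$, and let $\rho$ be the density of $G_j$ in the resulting box $B=x+W^k$. Then $\rho\ge\gamma/2$, and (\ref{coset}) gives
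\[\nm{1_{G_j}|_B}_{d,K}\le(1+O(1/K))\rho.\]

For $1\le i\le j$ and $y\in W$, let
\[f_i(y)=\rho^{-1}\Pr_{\psi\in W^k}[x+\psi\in G_j\mid\psi e_i=y].\]
The function $f_i(\psi e_i)$ is an average of translates of $\rho^{-1}1_{G_j}(x+\psi)$, so $\nm{f_i}_{d,K}\le1+O(1/K)$. Let $f_0$ be the indicator function of those $y$ for which $xe_{j+1}+y$ has colour $c_0(e_{j+1})$, normalized to have mean $1$. Apply Lemma~\ref{count} with $e_0=e_{j+1}$, or pairwise independence if $j\le1$. Since $f_i\le2/\gamma$ for $i\ge1$ and $f_0\le2q^u$, the density of $G_{j+1}$ in $B$ is at least $(\gamma/2)^jq^{-u}/4$. The non-injective maps have density at most $q^{k-K}$ in $B$, which is smaller. So we can take $n_{j+1}=K^C$.
\end{proof}

\section{Erd\H{o}s-Hajnal}\label{ehsec}

It remains to pass from affine subspaces to linear ones. We look for a chain of subspaces in which each layer omits a colour, in the spirit of the `targets' of [\ref{src}]. Choosing the layers one after another would cost a power of the dimension each time, and stability lets us avoid this. Constants in this section may depend on $q$, $s$ and $D$.

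\begin{theorem}\label{chain}
Let $A_1,\dots,A_s\subseteq V$ contain $0$ and be closed under scalar multiplication, and let $D\ge2$. Suppose that, for every $u\ge2$, each $u^D$-dimensional subspace of $V$ contains a $u$-dimensional affine subspace disjoint from some $A_\kappa$. If $r\ge2$ and $\dim V\ge r^C$, then some $r$-dimensional subspace meets some $A_\kappa$ only in $0$.
\end{theorem}
\begin{proof}
Let $T=sr$, and let $\Delta$ be a large constant multiple of $T$. Put $t_i=(T+1-i)\Delta$ and $t=t_0$. For $0\le i\le T$, let $G_i$ be the set of $x\in V^t$ such that, for each $l\le i$, the \emph{layer} $x_l+\langle x_{l+1},\dots,x_{t_i}\rangle$ is disjoint from some $A_\kappa$.

It suffices to find $x\in G_T$. Indeed, $r$ of its layers then avoid the same $A_\kappa$. Every nontrivial linear combination of the corresponding $x_l$ is a nonzero multiple of a member of one of these layers, so lies outside $A_\kappa$. In particular these $x_l$ are independent, and their span is the required subspace.

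Let $d=D+2$, and let $N$ be a large constant multiple of $t^{D+1}$. Apply Corollary~\ref{stableq}, with $K=(dNt)^D$, to
\[F(x)=\max\{16^{i-T}:x\in G_i\}.\]
We obtain $W\subseteq X$ and a box $B=x+W^t$. Let $i$ be maximal such that $G_i$ has density at least $16^{-T}/T$ in $B$, and suppose for a contradiction that $i<T$. Then $\E_BF\le2\cdot16^{i-T}$, so
\begin{equation}\label{small}
\nm{1_{G_{i+1}}|_{X^t}}_{d,N}\le\tfrac14.
\end{equation}

For $l\le i$, let $X_l=W+\langle x_{l+1},\dots,x_{t_i}\rangle$. There are $\kappa_1,\dots,\kappa_i$ such that, with probability at least $\eta=(16s)^{-T}/T$, a random member of $B$ has its $l$th layer disjoint from $A_{\kappa_l}$ for every $l\le i$. The $q^{t_i-l}$ points of that layer, indexed by their coefficients, are pairwise independent, and a random one of them is uniform in $x_l+X_l$. By Chebyshev's inequality, $A_{\kappa_l}$ has density at most $q^{T-t_i}/\eta$ in $x_l+X_l$.

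Now let $y$ be a uniform $d\times N$ array of elements of $X^t$. We bound from below the probability that every sum $\Sigma y_v$ lies in $G_{i+1}$. First require, for each $l\le i$, that the $l$th coordinates of the entries lie in $x_l+X_l$ in the first row and in $X_l$ in the other rows. Require also that all later coordinates lie in $W$. This has probability at least $q^{-edNt^2}$.

The later coordinates are now $u=dN(t-i)$ uniform vectors in $W$. Require next that layer $i+1$ of every $\Sigma y_v$ avoids some $A_\kappa$. Each $u^D$-dimensional subspace of $W$ contains a linearly independent solution: take a $u$-dimensional affine subspace $z+U$ avoiding some $A_\kappa$, use a basis of $U$, and add $z$ to the vectors in coordinate $i+1$ of the first row. By averaging, this requirement holds with conditional probability at least $q^{-u^{D+1}}/4$.

Given both requirements, each point of the $l$th layer of each $\Sigma y_v$ is uniform in $x_l+X_l$, for $l\le i$. So the probability that one of them lies in the corresponding $A_{\kappa_l}$ is at most
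\[N^dTq^{t_{i+1}}\cdot q^{T-t_i}/\eta=N^dTq^{T-\Delta}/\eta\le\tfrac12,\]
by the choice of $\Delta$. Altogether, the required probability is at least
\[\tfrac18q^{-edNt^2-(dNt)^{D+1}}>4^{-N^d},\]
by the choice of $d$ and $N$. This contradicts (\ref{small}).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
For each of the at most $q^k$ colours $\kappa$ of $c_0$, let $A_\kappa$ consist of $0$ and the vectors of colour $\kappa$. Every restriction of a $c_0$-free colouring is $c_0$-free, so by Theorem~\ref{affine} these sets satisfy the hypothesis of Theorem~\ref{chain}. That theorem gives the required subspace.
\end{proof}

\section*{References}
\newcounter{refs}
\begin{list}{[\arabic{refs}]}{\usecounter{refs}\setlength{\leftmargin}{10mm}\setlength{\itemsep}{0mm}}
\item\label{bk} A. Bishnoi, G. Kucheriya, Multicolor vector space Ramsey numbers over the binary field, arXiv:2607.17263.
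\item\label{src} C. Chun, J. D. Douthitt, W. Ge, T. Huynh, M. E. Kroeker, P. Nelson, Rainbow triangles and the Erd\H{o}s-Hajnal problem in projective geometries, arXiv:2505.13781.
\item\label{eh} P. Erd\H{o}s, A. Hajnal, Ramsey-type theorems, Discrete Appl. Math. 25 (1989), 37--52.
\item\label{fy} B. Frederickson, L. Yepremyan, Vector space Ramsey numbers and weakly Sidorenko affine configurations, arXiv:2308.13489.
\item\label{gow} W. T. Gowers, A new proof of Szemer\'edi's theorem, Geom. Funct. Anal. 11 (2001), 465--588.
\item\label{ggmt} W. T. Gowers, B. Green, F. Manners, T. Tao, Marton's conjecture in abelian groups with bounded torsion, arXiv:2404.02244.
\item\label{gm} W. T. Gowers, L. Mili\'cevi\'c, An inverse theorem for Freiman multi-homomorphisms, arXiv:2002.11667.
\item\label{glr} R. L. Graham, K. Leeb, B. L. Rothschild, Ramsey's theorem for a class of categories, Adv. Math. 8 (1972), 417--433.
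\item\label{gt} B. Green, T. Tao, The distribution of polynomials over finite fields, with applications to the Gowers norms, Contrib. Discrete Math. 4 (2009), 1--36.
\item\label{hat} H. Hatami, Graph norms and Sidorenko's conjecture, Israel J. Math. 175 (2010), 125--150.
\item\label{hp} Z. Hunter, C. Pohoata, On off-diagonal Ramsey numbers for vector spaces over $\bF_2$, arXiv:2309.02424.
\item\label{jan} O. Janzer, Polynomial bound for the partition rank vs the analytic rank of tensors, Discrete Anal. 2020:7.
\item\label{klm} Z. Kelley, S. Lovett, R. Meka, Explicit separations between randomized and deterministic number-on-forehead communication, STOC 2024.
\item\label{km} Z. Kelley, R. Meka, Strong bounds for 3-progressions, FOCS 2023, 933--973.
\item\label{lz} A. Lampert, T. Ziegler, Relative rank and regularization, Forum Math. Sigma 12 (2024).
\item\label{lov} S. Lovett, The analytic rank of tensors and its applications, Discrete Anal. 2019:7.
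\item\label{m19} L. Mili\'cevi\'c, Polynomial bound for partition rank in terms of analytic rank, Geom. Funct. Anal. 29 (2019), 1503--1530.
\item\label{m26} L. Mili\'cevi\'c, A quasipolynomial inverse theorem for the $\mathsf U^k(\bF_p^n)$ norm in the high characteristic, arXiv:2609.33733.
\item\label{oa} OpenAI, Quasipolynomial bounds for arithmetic progressions, preprint (2026), github.com/openai/math.
\item\label{ss} T. Schoen, O. Sisask, Roth's theorem for four variables and additive structures in sums of sparse sets, Forum Math. Sigma 4 (2016), e5.
\item\label{she} S. Shelah, Primitive recursive bounds for van der Waerden numbers, J. Amer. Math. Soc. 1 (1988), 683--697.
\item\label{tw} M. Tulsiani, J. Wolf, Quadratic Goldreich-Levin theorems, SIAM J. Comput. 43 (2014), 730--766.
\end{list}
\end{document}
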